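\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6.7in,9.4in}]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\Z{\mathbb Z}
\newcommand\pa{\partial}
\newcommand\na{\nabla}
\newcommand\ve{\varepsilon}
\newcommand\cL{\mathcal L}
\newcommand\cG{\mathcal G}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cN{\mathcal N}
\newcommand\cK{\mathcal K}
\newcommand\cX{\mathcal X}
\newcommand\sD{\mathsf D}
\newcommand\bP{\mathbf P}
\newcommand\fa{\mathfrak a}
\newcommand\br[1]{\langle #1\rangle}
\DeclareMathOperator\dive{div}
\DeclareMathOperator\curl{curl}
\allowdisplaybreaks

\begin{document}

\title{The transition threshold of rotating Couette flow\\ for analytic perturbations is $1/3$}
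\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the transition threshold of the Couette flow for the three-dimensional Navier--Stokes--Coriolis system on $\T\times\R^2$ in the class of analytic perturbations, for every rotation rate with positive Bradshaw--Richardson number. If the initial perturbation has size at most
$$\epsilon_0\,\mathrm{Re}^{-\frac13}(\log \mathrm{Re})^{-3},$$
then the solution is global, stays close to the Couette flow in the Lipschitz norm, and converges to it. In the other direction, there are analytic perturbations of size $\mathrm{Re}^{-1/3}(\log\mathrm{Re})^{3}$ whose vorticity becomes arbitrarily large as $\mathrm{Re}\to\infty$. For each $\alpha>\frac13$, stability at the size $\mathrm{Re}^{-\alpha}$ also holds in a Gevrey class, and so for compactly supported data. The best previous result required $\alpha>\frac23$, for Sobolev data. The proof combines a constant-coefficient energy for the full velocity, a frame adapted to the inertial waves, and a bilinear local smoothing estimate for the zero modes.
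\end{abstract}

\section{Introduction}

We study the Navier--Stokes--Coriolis system
\begin{equation*}
\pa_t\tilde u+\tilde u\cdot\na\tilde u+\beta e_3\times\tilde u-\nu\Delta\tilde u+\na\tilde p=0,\qquad \dive\tilde u=0,
\end{equation*}
for $(x,y,z)\in\T\times\R^2$, where $\T=\R/2\pi\Z$, $\beta$ is the rotation rate and $\nu=\mathrm{Re}^{-1}$. The Couette flow $(y,0,0)$ is a steady solution. The perturbation $u=\tilde u-(y,0,0)$ solves
\begin{equation}\label{eq}
\pa_tu+y\pa_xu+Ju-\nu\Delta u+u\cdot\na u+\na p=0,\qquad \dive u=0,\qquad u|_{t=0}=u_{in},
\end{equation}
where
\begin{equation}\label{pres}
Ju=((1-\beta)u^2,\beta u^1,0),\qquad -\Delta p=\dive(\tilde Ju+u\cdot\na u),\qquad \tilde Ju=((2-\beta)u^2,\beta u^1,0).
\end{equation}
Throughout, the Bradshaw--Richardson number is positive:
$$B_\beta=\beta(\beta-1)>0 .$$
This is the linearly stable regime. It contains the Keplerian shear, for which $\beta=\frac43$.

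We write $f_0$ for the average of $f$ in $x$ (the zero modes) and $f_{\ne}=f-f_0$. Let $\bP$ be the Leray projection on vector fields independent of $x$. Then
\begin{equation}\label{eq0}
\pa_tu_0+\cL u_0=-\bP(u\cdot\na u)_0,\qquad \cL=\bP J-\nu\Delta .
\end{equation}

\subsection{Background and known results}

The transition threshold problem goes back to Trefethen et al.\ \cite{TTRD}. It asks for the smallest $\alpha$ such that perturbations of size $\nu^\alpha$ in a given norm stay close to the laminar flow. For the two-dimensional Couette flow, stability holds with $\alpha=0$ in Gevrey classes \cite{BMV} and with $\alpha=\frac13$ in Sobolev spaces \cite{MZ,WZ2}. In three dimensions without rotation, the lift-up effect amplifies the zero modes by a factor $\nu^{-1}$. Stability was proved there with $\alpha=\frac32$ in Sobolev spaces \cite{BGM1} and $\alpha=1$ in Gevrey classes \cite{BGM2}, and later with $\alpha=1$ in $H^2$ \cite{WZ1,CWZ}.

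When $B_\beta>0$, the lift-up effect is replaced by dispersive inertial waves. On $\T\times\R\times\T$, Huang, Sun and Xu \cite{HSX} obtained $\alpha=1$. Coti Zelati, Del Zotto and Widmayer \cite{CDW2}, building on their work on stratified flows \cite{CDW1}, reached $\alpha=\frac89$ for data with vanishing average in $(x,z)$. The closest result to ours is that of Li, Sun, Wang, Wei and Zhang \cite{LSWWZ}. For Sobolev data they proved stability with $\alpha=\frac56$ on $\T\times\R\times\T$ and with any $\alpha>\frac23$ on $\T\times\R^2$, and they proposed $\frac23$ as the natural exponent. The exponent $\frac23$, up to logarithms, has since been reached for stratified flows by Chen and Zhang \cite{CZ} and for rotating stratified flows by Huang, Luo, Sun, Wu and Xu \cite{HLSWX}. We know of no earlier result for \eqref{eq} below $\frac23$, in any class of three-dimensional perturbations.

\subsection{Main results}

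For $\lambda_0>0$ and $0<s\le1$ we use the norm
$$\|u\|_{\cG^s}=\|e^{\lambda_0\br{\na}^s}u\|_{L^2(\T\times\R^2)}+\|u_0\|_{W^{20,1}(\R^2)} .$$
The case $s=1$ is the analytic class. The second term is a localization assumption on the zero modes, of the kind already used in \cite{CDW2,LSWWZ}.

\begin{theo}[Nonlinear stability]\label{th1}
Let $B_\beta>0$, $\lambda_0>0$ and $0<s\le1$. There are constants $\nu_0,\epsilon_0,C>0$, depending only on $\beta,\lambda_0,s$, with the following property. If $0<\nu\le\nu_0$ and $u_{in}$ is divergence free with
\begin{equation}\label{small}
\ve:=\|u_{in}\|_{\cG^s}\le\epsilon_0\,\nu^{\frac13+\frac92(1-s)}|\log\nu|^{-3},
\end{equation}
then \eqref{eq} has a unique global smooth solution, and for all $t\ge0$
\begin{equation}\label{main1}
\|u(t)\|_{L^2\cap L^\infty}+\nu^{\frac13}\|\na u(t)\|_{L^\infty}\le C\ve .
\end{equation}
\end{theo}

\begin{theo}[Asymptotic behavior]\label{th2}
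The solution in Theorem \ref{th1} tends to zero in $H^{14}$ as $t\to\infty$. Its non-zero modes satisfy the inviscid damping and enhanced dissipation estimate
\begin{equation}\label{main2}
\|u_{\ne}(t)\|_{L^2}+\br t\|u^2_{\ne}(t)\|_{L^2}\le C\ve e^{-c\nu^{1/3}t}
\end{equation}
for some $c=c(\beta,\lambda_0,s)>0$. Its zero modes satisfy $\|u_0(t)\|_{H^{14}}\le C\ve$ and
\begin{equation}\label{main3}
\|u_0(t)\|_{L^\infty}\le \frac{C\ve}{\br t^{1/2}}+C\ve^2\nu^{-\frac16}|\log\nu|^{\frac12},\qquad
\|(u_0^3,\pa_yu_0)(t)\|_{L^\infty}\le\frac{C\ve}{\br t}+C\ve^2|\log\nu| .
\end{equation}
\end{theo}

The exponent $\frac13$ cannot be lowered.

\begin{theo}[Optimality]\label{th3}
Let $B_\beta>0$ and $\lambda_0>0$. There are $\nu_0,\delta,c,C>0$ such that the following holds for $0<\nu\le\nu_0$ and $|\log\nu|^2\le R\le\nu^{-1/15}$. There is a divergence-free $u_{in}$ whose solution is smooth on $[0,\delta\nu^{-1/3}]$ and satisfies
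$$\|u_{in}\|_{\cG^1}\le CR^{\frac32}\nu^{\frac13},\qquad \|\curl u(\delta\nu^{-\frac13})\|_{L^\infty}\ge cR^{\frac12}.$$
\end{theo}

Together, Theorems \ref{th1} and \ref{th3} give the dichotomy
\begin{equation}\label{dich}
\lim_{\nu\to0}\ \sup_{\|u_{in}\|_{\cG^1}\le\nu^\alpha}\ \sup_{t}\|\na u(t)\|_{L^\infty}=
\begin{cases}0,&\alpha>\frac13,\\ \infty,&\alpha<\frac13.\end{cases}
\end{equation}
This is the sense in which the threshold equals $\frac13$. The choice $R=|\log\nu|^2$ places it between $\nu^{1/3}|\log\nu|^{-3}$ and $\nu^{1/3}|\log\nu|^3$.

\begin{rema}
Given $\alpha>\frac13$, Theorem \ref{th1} covers data of size $\nu^\alpha$ in $\cG^s$ for all $s<1$ close to $1$. These classes contain compactly supported fields. We have not optimized the coefficient $\frac92$, the power of the logarithm, or the Sobolev indices. Our regularity assumption is stronger than that of \cite{LSWWZ}, and we make no claim about the threshold in Sobolev spaces.
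\end{rema}

\begin{rema}
Theorem \ref{th3} shows that above the threshold the vorticity of the perturbation can exceed that of the Couette flow by an unbounded factor. Like the lift-up effect, the mechanism is a transient growth that persists in the nonlinear equation. We do not prove that the resulting thin shear layers break down into turbulence.
\end{rema}

\subsection{Obstacles \& strategies}

The exponent $\frac13$ is suggested by the exact solution $u=(0,0,\ve e^{-\nu(t+t^3/3)}\cos(x-ty))$. It has infinite energy, and its vorticity reaches the size $\ve\nu^{-1/3}$. For $\ve\approx\nu^{1/3}$ the mixing time $\nu^{-1/3}$ is comparable to $\ve^{-1}$. We set
$$L=|\log\nu|,\qquad T_*=\nu^{-\frac13}L,$$
and use different arguments before and after $T_*$.

\subsubsection{Non-zero modes}

We estimate the velocity itself, in the energy $\frac{\beta}{\beta-1}|u^1|^2+|u^2|^2+|u^3|^2$, which \cite{LSWWZ} used for the zero modes. For the non-zero modes, the only linear term that survives in this energy contains $\pa_xp$. It produces growth only before the Orr critical time (Lemma \ref{lem-lin}).

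On $[0,T_*]$ we let the radius of analyticity decrease, as in \cite{LO,BM}. A decrease at the rate $1/(\br tL)$ absorbs all the Orr growth except for a factor $L$, so no weight for echo cascades is needed. In the frame $x-ty$ the dangerous term is $tu^2\pa_x u$. Incompressibility removes the factor $t$ from $tu^2_{\ne}$, but not from $tu_0^2$. Here rotation helps, because $(\beta-1)u_0^2=\pa_tu_0^1+\cdots$ is a time derivative. We can therefore remove $tu_0^2$ by the shift $\psi\approx tu_0^1/(1-\beta)$ in $x$, which has size $\ve t\ll1$. Solution-dependent frames originate in \cite{BM,BGM2}, and a related identity is used for stratified zero modes in \cite{CZ}. We truncate $\psi$ at frequencies of order $t$, and this prevents a loss of derivatives in the pressure.

At time $T_*$ the non-zero modes are smaller than any power of $\nu$. They must still be shown to decay in the presence of zero modes of size almost $\nu^{1/3}$. Multipliers of the type introduced in \cite{BGM1} vary on the scale one in the $z$-frequency, and their commutator with $u_0^2\pa_y$ costs a factor $\nu^{-1/3}$. We use a multiplier that depends on this frequency only on the scale $\nu^{-1/3}$.

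\subsubsection{Zero modes}

The zero modes form a two-dimensional Boussinesq system. We have to control it at least until $\nu^{-1}\approx\ve^{-3}$, which is well beyond the inviscid time scales of \cite{EW,JW}. It was observed in \cite{LSWWZ} that each term of $u_0\cdot\na u_0=u_0^2\pa_yu_0+u_0^3\pa_zu_0$ contains a ``good component'', $\pa_yu_0$ or $u_0^3$, with decay rate $t^{-1}$.

We add two facts. First, the good components satisfy a local smoothing estimate in $z$. Second, the slowly decaying part of a localized wave stays near a fixed height $z$. We pair these facts as Kenig, Ponce and Vega \cite{KPV} pair smoothing and maximal function estimates. The result is a bilinear estimate with only a logarithmic loss in $\nu$. It controls all frequencies below $\nu^{-1/5}$, while viscosity controls those above $\nu^{-1/6}$, and the two ranges overlap.

\medskip
\noindent\textbf{Notation.} Implicit constants depend only on $\beta,\lambda_0,s$, and $\nu$ is always small in terms of them. We write $\br a=(1+|a|^2)^{1/2}$ and $a_+=\max(a,0)$. We fix $\sigma=125$ and a smooth $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. The letters $M,N$ denote dyadic numbers in $2^\Z$. The Littlewood--Paley projection on $\R^2$ is $P_N$, and $f_N=P_Nf$.

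\medskip
\noindent\textbf{Organization.} Section \ref{s2} introduces the frame and the multipliers. Section \ref{s3} states three a priori estimates, which are proved in Sections \ref{s4}--\ref{s6}. The theorems are proved in Section \ref{s7}. The linear estimates for the zero modes are in Appendix \ref{app}.

\section{Preliminaries}\label{s2}

In the variables $(x-ty,y,z)$, the linear part of \eqref{eq} has coefficients that depend only on time. The usual energy method therefore gives a unique maximal solution in $H^\infty=\bigcap_nH^n$ for data in $H^\infty$. It can be continued as long as $\|\na u\|_{L^\infty}$ stays bounded. All the computations below concern this solution.

\subsection{The energy structure}

Let $\kappa=\frac\beta{\beta-1}>0$, $K=\mathrm{diag}(\kappa,1,1)$ and $|a|_K^2=Ka\cdot\bar a$. The matrix $KJ$ is skew-symmetric. We denote by $\zeta=(k,\zeta_2,l)$ the frequency dual to $(x,y,z)$, and we put $r=\zeta_2/k$ when $k\ne0$.

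\begin{lemm}\label{lem-lin}
There is $C_\beta>0$ such that, for $k\ne0$, $a\in\mathbb C^3$ and $q=i\zeta\cdot\tilde Ja/|\zeta|^2$,
$$-(\kappa-1)\,\mathrm{Re}\big(ikq\,\overline{a^1}\big)\le\gamma(\zeta)|a|_K^2,\qquad \gamma(\zeta):=\frac{(k\zeta_2)_++C_\beta k^2}{|\zeta|^2}.$$
Moreover $\gamma(\zeta)\le(1+C_\beta)|k|/|\zeta|$ and $\gamma(\zeta)\le h(r):=(r_++C_\beta)/(1+r^2)$.
\end{lemm}

\begin{proof}
Since $\kappa-1=1/(\beta-1)$, the left-hand side equals
$$|\zeta|^{-2}\Big(\kappa k\zeta_2|a^1|^2+\frac{2-\beta}{\beta-1}k^2\,\mathrm{Re}\big(a^2\overline{a^1}\big)\Big).$$
The bounds on $\gamma$ are immediate.
\end{proof}

\subsection{Change of frame}

Fix two parameters
\begin{equation}\label{RT}
1\le R\le\nu^{-\frac1{15}},\qquad 1\le T\le T_* .
\end{equation}
Theorem \ref{th1} uses only $R=1$ and $T=T_*$. The other values serve for Theorem \ref{th3}. For $\xi=(k,\eta,l)\in\Z\times\R^2$ let
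$$[\xi]=(1+k^2+R^2\eta^2+R^2l^2)^{\frac12}.$$
Let $\Pi_t$ be the multiplier with symbol $\chi(8[\xi]/t)$. It vanishes for $t\le4$. We define
$$\psi=\frac t{1-\beta}\Pi_tu_0^1,\qquad X=x-ty-\psi(t,y,z),\qquad U(t,X,y,z)=u(t,x,y,z),$$
and keep the letter $p$ for the pressure. This map preserves the measure and the averages in $x$, so $U_0=u_0$.

On functions of the new variables, $\na$ means $(\pa_X,\pa_y,\pa_z)$, $\xi$ is the dual frequency, and $\zeta=(k,\eta-kt,l)$. The original gradient becomes
$$\na_\psi=\na_L-S,\qquad \na_L=(\pa_X,\pa_y-t\pa_X,\pa_z),\qquad S=(\na\psi)\,\pa_X .$$
With $\dive_\psi=\na_\psi\cdot{}$ and $\Delta_\psi=\na_\psi\cdot\na_\psi$, the system \eqref{eq} reads
\begin{equation}\label{eqU}
\pa_tU+b\cdot\na U+JU+\na_\psi p=\nu\Delta_\psi U,\qquad \dive_\psi U=0,
\end{equation}
where $b=(U^1-tU^2-U\cdot\na\psi-\pa_t\psi,\,U^2,\,U^3)$.

\begin{lemm}\label{lem-b}
With $\cN=\big(b_{\ne}\cdot\na(U+U_0)\big)_{\ne}$, we have
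\begin{align}
&b^1_{\ne}=-\pa_X^{-1}(\pa_yU^2_{\ne}+\pa_zU^3_{\ne}),\qquad -\Delta_\psi p_{\ne}=\dive_\psi(\tilde JU_{\ne}+\cN),\label{bne}\\
&b^1_0=U_0^1-U_0\cdot\na\psi-t(1-\Pi_t)U_0^2-\frac{(\Pi_t+t\pa_t\Pi_t)U_0^1+t\Pi_t\big(\nu\Delta U_0^1-\dive(UU^1)_0\big)}{1-\beta}.\label{b0}
\end{align}
\end{lemm}

\begin{proof}
The constraint $\dive_\psi U=0$ says that $\pa_Xb^1+\pa_yU^2+\pa_zU^3=0$. This is the first identity. The second follows from \eqref{pres}, because $\dive(u_0\cdot\na u_{\ne})=\dive(u_{\ne}\cdot\na u_0)$ and $U_{\ne}\cdot\na_\psi=b_{\ne}\cdot\na$. For \eqref{b0}, differentiate $\psi$ in time and use $\pa_tU_0^1=-(1-\beta)U_0^2+\nu\Delta U_0^1-\dive(UU^1)_0$.
\end{proof}

On non-zero modes we write $\sD=|\na_L|$ for the multiplier with symbol $|\zeta|\ge1$. Since $|k|t\le|\eta|+|\zeta|$,
\begin{equation}\label{orr}
|k|/|\zeta|\lesssim\min\{1,[\xi]/\br t\}\qquad(k\ne0).
\end{equation}

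\subsection{The Fourier multipliers}

\noindent\textbf{Multipliers for $t\le T$.} Let
\begin{gather*}
\omega(\xi)=\min\{[\xi],\nu^{-\frac32}\}^s,\qquad \theta=\nu^{\frac32(1-s)},\qquad \rho=C_1\Big(1+\frac L{\theta R}\Big),\\
\lambda(t)=\frac{\lambda_0}8\Big(4-\frac{\log(1+t)}L-\frac tT\Big),\qquad \Gamma(t)=-\lambda'(t)=\frac{\lambda_0}8\Big(\frac1{(1+t)L}+\frac1T\Big).
\end{gather*}
Then $\lambda_0/4\le\lambda\le\lambda_0/2$ on $[0,T]$. For $k=0$ put $j=R^{1/2}$ and $m=1$. For $k\ne0$ put
$$j=e^{c_0\nu t^3},\qquad m=\exp\int_{-\infty}^{\min\{r,\rho\}}h(r')\,dr',\qquad r=\frac\eta k-t .$$
The constants $c_0$ and $C_1\ge1$ are fixed in the next lemma.

\begin{lemm}\label{lem-m}
Let $\cD=\Gamma\omega+\nu|\zeta|^2$. If $c_0$ is small and $C_1$ is large, then for $0\le t\le T$
\begin{gather}
1\le m\lesssim\min\{\rho,[\xi]\},\qquad \cD\gtrsim\theta\Gamma[\xi]\gtrsim\theta[\xi]/T,\label{m1}\\
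\frac{\pa_tj}j+\frac{\pa_tm}m+h(r)\le\frac12\cD\qquad(k\ne0).\label{m2}
\end{gather}
\end{lemm}

\begin{proof}
Integrating $h$ gives $m\lesssim\br{\min\{r,\rho\}_+}$, and $r\le|\eta|$. This proves the bound on $m$.

If $[\xi]\le\nu^{-3/2}$, then $\omega\ge\theta[\xi]$. Otherwise $|\zeta|\gtrsim[\xi]/(R\br t)$. Since $R^2T\le\nu^{-1/2}$ by \eqref{RT}, we then have $\nu|\zeta|^2\gtrsim[\xi]/\br t\gtrsim\Gamma[\xi]$. This proves \eqref{m1}.

The left-hand side of \eqref{m2} equals $3c_0\nu t^2+h(r)\mathbf 1_{r\ge\rho}$. If $t\le1$ or $|\eta|\le t/2$, then $\nu|\zeta|^2\ge\nu t^2/4$. In the remaining case $\Gamma\omega\gtrsim t^{s-1}/L\ge\nu t^2$, because $\nu T_*^{3-s}L\le1$. Hence $3c_0\nu t^2\le\cD/4$ for small $c_0$.

If $r\ge\rho$, then $|\eta|\ge1+t$, so $\cD\gtrsim\theta R/L$ by \eqref{m1}. On the other hand $h(r)\lesssim1/\rho\le\theta R/(C_1L)$. Hence $h(r)\le\cD/4$ for large $C_1$.
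\end{proof}

\noindent\textbf{The multiplier for $t\ge T_*$.} This multiplier acts on non-zero modes in the original variables. Let $\rho_1=C_2\nu^{-1/3}$ and $\chi_*=\chi(l/(\rho_1k))$, and put
\begin{gather*}
g(r)=\Big(\frac2{\br r}+\frac{C_\beta}{\br r^2}+\nu^{\frac13}\Big)\mathbf 1_{|r|\le\rho_1},\qquad \mu(\zeta)=\exp\Big(\chi_*\int_{-\infty}^rg(r')\,dr'\Big),\\
\Theta(\zeta)=\nu^{\frac13}+\nu|\zeta|^2+\frac{\chi_*}{\br r}.
\end{gather*}

\begin{lemm}\label{lem-mu}
If $C_2\geq1$ is large, then
\begin{equation}\label{mu1}
1\le\mu\lesssim\nu^{-\frac43},\qquad \chi_*g(r)+\nu|\zeta|^2-\gamma(\zeta)\gtrsim\Theta(\zeta).
\end{equation}
If $\zeta-\zeta'=d=(0,d_2,d_3)$, then
\begin{equation}\label{mu2}
\mu(\zeta)\lesssim\br d^8\mu(\zeta'),\qquad |\mu(\zeta)-\mu(\zeta')|\,|\zeta'|\lesssim L\nu^{-\frac13}\br d^{12}\mu(\zeta')\,\Theta(\zeta)^{\frac12}\Theta(\zeta')^{\frac12}.
\end{equation}
\end{lemm}

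\begin{proof}
The integral of $g$ over an interval of length $\ell$ is at most $4\log\br\ell+C$. In particular $\int_\R g\le4\log\rho_1+C$, which gives the bound on $\mu$.

If $|l|\le\rho_1|k|$ and $|r|\le\rho_1$, then $\chi_*=1$ and $g-\gamma\ge g-h\ge\br r^{-1}+\nu^{1/3}$. Otherwise $|\zeta|\ge\rho_1|k|$. Then $\gamma\le(1+C_\beta)/\rho_1\le\frac12\nu|\zeta|^2$ for large $C_2$. In this case also $\nu^{1/3}\le\nu|\zeta|^2$ and $\chi_*/\br r\le\chi_*g+\rho_1^{-1}$. This proves \eqref{mu1}.

Next,
$$|\log\mu(\zeta)-\log\mu(\zeta')|\le4\log\br{d_2}+\min\{1,C|d_3|/\rho_1\}\,4\log\rho_1+C\le8\log\br d+C,$$
which is the first bound in \eqref{mu2}.

We have $g\lesssim\br r^{-1}$, and $|\zeta|\lesssim|k|(\br r+\rho_1)$ on the support of $\chi_*$. Therefore
$$|\zeta||\pa_{\zeta_2}\log\mu|\lesssim1+\rho_1\chi_*/\br r\lesssim\nu^{-\frac13}\Theta,\qquad |\zeta||\pa_l\log\mu|\lesssim L\nu^{\frac13}|\zeta|\le L\nu^{-\frac13}\Theta .$$
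Also $\Theta(\zeta)\lesssim\br d^2\Theta(\zeta')$, because $|\zeta'|\ge1$ and $|\chi_*(\zeta)-\chi_*(\zeta')|\lesssim\nu^{1/3}|d|$. So at any point $\zeta''$ of the segment from $\zeta'$ to $\zeta$,
$$\mu(\zeta'')\lesssim\br d^8\mu(\zeta'),\qquad |\zeta'|\lesssim\br d|\zeta''|,\qquad \Theta(\zeta'')\lesssim\br d^2\min\{\Theta(\zeta),\Theta(\zeta')\}.$$
Integrating the gradient of $\mu$ along the segment gives the second bound in \eqref{mu2}.
\end{proof}

\section{Construction of the energy functionals}\label{s3}

For functions of $(X,y,z)$ and $t\le T$ we use the time-dependent norms
$$\|f\|_\tau=R^{-1}\big\|j\,e^{\lambda(t)\omega}[\xi]^\tau\hat f\big\|_{L^2_\xi}.$$
Since $\omega$ is bounded, they are finite on $H^\infty$. For $u_{in}$ they are evaluated at $t=0$. With $A=mje^{\lambda\omega}[\xi]^\sigma$, we define
$$\br{f_1,f_2}_A=R^{-2}\,\mathrm{Re}\sum_k\int A^2\hat f_1\cdot\overline{\hat f_2}\,d\eta\, dl,\qquad \cE(t)=\br{U,KU}_A .$$

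\begin{prop}[The mixing time]\label{p1}
There are $c_1,C>0$, independent of $\nu$, $R$ and $T$, with the following property. If \eqref{RT} holds and
\begin{equation}\label{cond}
\rho^2R^{-\frac12}T\,\|u_{in}\|_{\sigma+1}\le c_1\theta,
\end{equation}
then the solution exists on $[0,T]$ and satisfies $\|U(t)\|_\sigma\le C\|u_{in}\|_{\sigma+1}$ there.
\end{prop}

In the next two propositions, $u$ is a smooth solution on $[0,T_1]$, and norms in time are taken over $I=[T_*,T_1]$. The constants do not depend on $T_1$. Let $\cX=W^{20,1}(\R^2)\cap H^{120}(\R^2)$. We split $u_0=V+w$, where
\begin{equation}\label{defV}
V(t)=e^{-t\cL}u_{in,0}-\int_0^{\min\{t,T_*\}}e^{-(t-\tau)\cL}\bP(u\cdot\na u)_0(\tau)\,d\tau .
\end{equation}
Thus $w=0$ for $t\le T_*$.

\begin{prop}[Zero modes]\label{p2}
Let $\ve\le\nu^{1/3}L^{-3}$, and suppose that
\begin{equation}\label{hyp2}
\|u_{in,0}\|_\cX+\int_0^{T_*}\|(u\cdot\na u)_0\|_\cX\,dt\lesssim\ve,\qquad \|(u_{\ne}\cdot\na u_{\ne})_0\|_{L^1_tH^{120}}\lesssim\ve^2 .
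\end{equation}
Then
$$Y:=\|(\pa_t+\cL)w\|_{L^1_tH^{14}}\lesssim\ve^2L,\qquad \|u_0\|_{L^\infty_tH^{14}}\lesssim\ve .$$
\end{prop}

\begin{prop}[Non-zero modes]\label{p3}
Suppose that $\|u_0\|_{H^{14}}\lesssim\nu^{1/3}L^{-3}$ and $\|u_{\ne}\|_{L^\infty}\lesssim\nu^3$ on $I$. Then there is $c_2=c_2(\beta)>0$ such that
$$\|u_{\ne}(t)\|_{L^2}\lesssim\nu^{-\frac43}e^{-c_2\nu^{1/3}(t-T_*)}\|u_{\ne}(T_*)\|_{L^2}\qquad(t\in I).$$
\end{prop}

\section{Energy estimates up to the mixing time}\label{s4}

Let $\fa(t)=R^{-1/2}\|U(t)\|_\sigma$. In this section we work on a time interval on which
\begin{equation}\label{boot}
\rho^2T\fa\le\delta_0\theta,
\end{equation}
for a small constant $\delta_0$. In particular $t\fa\le\delta_0$.

By the Cauchy--Schwarz inequality, $\|je^{\lambda\omega}\hat f\|_{L^1_\xi}\lesssim\|f\|_2$ uniformly in $R$. In particular $\|f\|_{L^\infty}\lesssim\|f\|_2$. The function $\omega$ is subadditive. Moreover $j(k'+k'')\le R^{1/2}j(k')j(k'')$, and $j(k'')=R^{-1/2}j(0)j(k'')$. Young's inequality therefore gives, for $\tau\ge0$,
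\begin{equation}\label{prod}
\|f_1f_2\|_\tau\lesssim R^{\pm\frac12}\big(\|f_1\|_2\|f_2\|_\tau+\|f_1\|_\tau\|f_2\|_2\big).
\end{equation}
The estimate always holds with the plus sign, and it holds with the minus sign if one factor is independent of $X$. We also note that $\|(\pa_yf,\pa_zf)\|_\tau\le R^{-1}\|f\|_{\tau+1}$.

\subsection{The transport and pressure terms}

\begin{lemm}\label{lem-tr}
For $2\le\tau\le\sigma-\frac12$ we have $\|b\cdot\na U\|_\tau+\|\cN\|_\tau\lesssim\fa\|U\|_{\tau+1}$.
\end{lemm}

\begin{proof}
By \eqref{bne}, $\|b^1_{\ne}\|_\tau\lesssim R^{-1}\|U\|_{\tau+1}$. So each term of $b_{\ne}\cdot\na=b^1_{\ne}\pa_X+U^2_{\ne}\pa_y+U^3_{\ne}\pa_z$ carries a factor $R^{-1}$. Then \eqref{prod} with the plus sign bounds $b_{\ne}\cdot\na U$ and $\cN$.

For $b_0\cdot\na U$ we use \eqref{prod} with the minus sign. It suffices to check that $\|b_0^1\|_\tau\lesssim\|U\|_{\tau+1}$. In \eqref{b0}, the symbols of $t(1-\Pi_t)$, $\Pi_t+t\pa_t\Pi_t$ and $\nu t\Pi_t\Delta$ are all $O([\xi])$. For the last one we use $\nu t^2\le1$. Finally, \eqref{prod} gives
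$$\|U_0\cdot\na\psi\|_\tau+t\|\dive(UU^1)_0\|_\tau\lesssim t\fa\|U\|_{\tau+1}.\qedhere$$
\end{proof}

We may assume that $U(t)\ne0$. To keep track of an extra half derivative we use the norm
$$\|f\|_*=\|f\|_{\sigma+\frac12}+\frac{\|U\|_{\sigma+1/2}}{\|U\|_\sigma}\|f\|_\sigma,\qquad\text{for which}\quad\|U\|_*=2\|U\|_{\sigma+\frac12}.$$
Below, $\|\cdot\|_\sharp$ stands for $\|\cdot\|_*$ or for any $\|\cdot\|_\tau$ with $3\le\tau\le\sigma$.

\begin{lemm}\label{lem-S}
Let $E$ be a component of $S\sD^{-1}$ or of $\sD^{-1}S$, acting on non-zero modes. Then
$$\|Ef\|_\sharp\lesssim t\fa\|f\|_\sharp,\qquad \|Ef\|_{\sigma-\frac12}\lesssim\fa\|f\|_*,\qquad \|Ef\|_{\sigma-1}\lesssim\fa\|f\|_\sigma .$$
\end{lemm}

\begin{proof}
Write $\xi=\xi'+\xi''$, where $\xi'=(0,\eta',l')$ is the frequency of $\psi$ and $\xi''=(k,\eta'',l'')$ is that of $f$. The operator $E$ is a bilinear multiplier in $(U_0^1,f)$. Its symbol is bounded by
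$$C\,t|\xi'|\,\frac{|k|}{|\tilde\zeta|}\,\mathbf 1_{[\xi']\le t/4},$$
where $\tilde\zeta$ is the value of $\zeta$ at $\xi$ or at $\xi''$.

If $[\xi']\le[\xi'']$, then $t|k|/|\tilde\zeta|\lesssim\min\{t,[\xi'']\}$ by \eqref{orr}. If $[\xi'']<[\xi']\le t/4$, then $|\eta|,|\eta''|\le t/2$. In that case $t|k|/|\tilde\zeta|\le2$ and $|\xi'|\le\min\{t,[\xi']\}$. In both cases the symbol is at most
$$C\min\{[\xi'],[\xi'']\}\cdot\min\big\{t,\max\{[\xi'],[\xi'']\}\big\}.$$
Arguing as for \eqref{prod}, we obtain for $\tau\ge1$
$$t^{-1}\|Ef\|_\tau+\|Ef\|_{\tau-1}\lesssim R^{-\frac12}\big(\|U\|_3\|f\|_\tau+\|U\|_\tau\|f\|_3\big).$$
The right-hand side is at most $C\fa\|f\|_\tau$ for $3\le\tau\le\sigma$, and at most $C\fa\|f\|_*$ for $\tau=\sigma+\frac12$.
\end{proof}

Let $n=\na_L\sD^{-1}$, so that $n\cdot n=-1$. On non-zero modes,
\begin{equation}\label{fact}
\na_\psi\sD^{-1}=n-S\sD^{-1},\qquad \sD^{-1}\dive_\psi=(n-\sD^{-1}S)\cdot{}\,.
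\end{equation}
Lemma \ref{lem-S} then shows that
\begin{equation}\label{ell}
\|(\sD^{-1}\Delta_\psi\sD^{-1}+1)f\|_\sharp\lesssim t\fa\|f\|_\sharp .
\end{equation}

\begin{lemm}\label{lem-p}
We have $\sD p_{\ne}=Q^L+Q^N$, where
$$\|Q^L\|_\sharp\lesssim\|U\|_\sharp,\qquad \|Q^L-n\cdot\tilde JU_{\ne}\|_\sharp\lesssim t\fa\|U\|_\sharp,\qquad \|Q^N\|_\tau\lesssim\fa\|U\|_{\tau+1}\quad\big(3\le\tau\le\sigma-\tfrac12\big).$$
\end{lemm}

\begin{proof}
Let $F\in H^\infty$ have no zero modes, let $-\Delta_\psi q=\dive_\psi F$, and put $Q=\sD q$. Undoing the change of variables shows that $Q\in H^\infty$. By \eqref{fact} and \eqref{ell},
$$\|Q-n\cdot F\|_\sharp\lesssim t\fa(\|Q\|_\sharp+\|F\|_\sharp).$$
For small $\delta_0$ this gives $\|Q\|_\sharp\lesssim\|F\|_\sharp$ and $\|Q-n\cdot F\|_\sharp\lesssim t\fa\|F\|_\sharp$. In view of \eqref{bne}, we apply this with $F=\tilde JU_{\ne}$ and with $F=\cN$, and use Lemma \ref{lem-tr}.
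\end{proof}

\subsection{Proof of Proposition \ref{p1}}

We pair \eqref{eqU} with $KU$ in $\br{\cdot,\cdot}_A$. The term $JU$ does not contribute. Since $m\lesssim\rho$, we have $|\br{f_1,f_2}_A|\lesssim\rho^2\|f_1\|_{\sigma-\tau}\|f_2\|_{\sigma+\tau}$ for every real $\tau$. Put
$$\mathcal R=\rho^2\fa\|U\|_{\sigma+\frac12}^2 .$$

\noindent\textbf{Transport and viscosity.} Lemma \ref{lem-tr} gives $|\br{b\cdot\na U,KU}_A|\lesssim\mathcal R$. The operators $\Delta_\psi$ and $\Delta_L=\na_L\cdot\na_L$ agree on zero modes. So \eqref{ell} gives
$$\nu|\br{(\Delta_\psi-\Delta_L)U,KU}_A|\lesssim\rho^2t\fa\,\nu\|\sD U_{\ne}\|_\sigma^2 .$$

\noindent\textbf{Pressure.} The zero modes of $p$ do not contribute, since $\pa_yU_0^2+\pa_zU_0^3=0$. For the non-zero modes we use $\na_L\cdot U=S\cdot U$. With $Q=Q^L+Q^N$,
\begin{equation}\label{pterm}
-\br{\na_\psi p,KU}_A=-(\kappa-1)\br{\pa_X\sD^{-1}Q,U^1}_A+\br{Q,\sD^{-1}S\cdot U}_A+\br{S\sD^{-1}Q,U}_A .
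\end{equation}
By \eqref{orr} and Lemma \ref{lem-p},
$$\|\pa_X\sD^{-1}(Q-n\cdot\tilde JU_{\ne})\|_{\sigma-\frac12}\lesssim\br t^{-1}\|Q^L-n\cdot\tilde JU_{\ne}\|_*+\|Q^N\|_{\sigma-\frac12}\lesssim\fa\|U\|_* .$$
Lemma \ref{lem-lin} therefore bounds the first term in \eqref{pterm} by
$$R^{-2}\sum_{k\ne0}\int h(r)A^2|\hat U|_K^2\,d\eta\,dl+C\mathcal R .$$
For the other two terms, Lemmas \ref{lem-S} and \ref{lem-p} give
\begin{align*}
|\br{Q^L,\sD^{-1}S\cdot U}_A|&\lesssim\rho^2\|Q^L\|_{\sigma+\frac12}\|\sD^{-1}S\cdot U\|_{\sigma-\frac12}\lesssim\mathcal R,\\
|\br{Q^N,\sD^{-1}S\cdot U}_A|&\lesssim\rho^2\|Q^N\|_{\sigma-\frac12}\|\sD^{-1}S\cdot U\|_{\sigma+\frac12}\lesssim t\fa\,\mathcal R,\\
|\br{S\sD^{-1}Q,U}_A|&\lesssim\rho^2\big(\fa\|Q^L\|_*+t\fa\|Q^N\|_{\sigma-\frac12}\big)\|U\|_{\sigma+\frac12}\lesssim\mathcal R .
\end{align*}

\noindent\textbf{Conclusion.} The time derivative of $e^{\lambda\omega}$ and the term $\nu\Delta_LU$ together produce the damping $\cD$. By \eqref{m2}, half of it absorbs the derivatives of $j$ and $m$ and the term containing $h$. By \eqref{m1}, we arrive at
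$$\frac12\cE'+\frac{c\theta}T\|U\|_{\sigma+\frac12}^2+c\nu\|\sD U_{\ne}\|_\sigma^2\le C\rho^2\fa\Big(\|U\|_{\sigma+\frac12}^2+t\nu\|\sD U_{\ne}\|_\sigma^2\Big).$$
For small $\delta_0$, \eqref{boot} now gives $\cE'\le0$. Since $1\le m\lesssim[\xi]$,
$$\|U(t)\|_\sigma^2\lesssim\cE(t)\le\cE(0)\lesssim\|u_{in}\|_{\sigma+1}^2 .$$
If $c_1$ is small, \eqref{cond} shows that \eqref{boot} holds strictly at $t=0$ and is strictly improved by this bound. Moreover $\|\na u\|_{L^\infty}\lesssim\br t\|U\|_\sigma$ stays bounded. A continuity argument completes the proof.\qed

\section{Estimates for the zero modes}\label{s5}

We prove Proposition \ref{p2}. Write $v=u_0=V+w$ and $F=(u_{\ne}\cdot\na u_{\ne})_0$. On $I$,
\begin{equation}\label{eqw}
(\pa_t+\cL)w=-\bP\big(V\cdot\na V+V\cdot\na w+w\cdot\na V+w\cdot\na w+F\big),\qquad w(T_*)=0,
\end{equation}
where $v\cdot\na=v^2\pa_y+v^3\pa_z$. The quantity $Y$ is continuous in $T_1$ and vanishes at $T_1=T_*$. Since $\ve^2L\le\nu^{2/3}L^{-5}$, it suffices to prove $Y\lesssim\ve^2L$ under the assumption
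\begin{equation}\label{bootY}
Y\le\nu^{\frac23}L^{-2}.
\end{equation}

\subsection{Linear estimates}

Let $\ell_N=\log(2+(\nu N^2)^{-1})$, and note that $\ell_N\lesssim L+(\log N^{-1})_+$. Put $w_N^{\rm g}=(w_N^3,N^{-1}\pa_yw_N)$ and
$$Y_N=\|P_N(\pa_t+\cL)w\|_{L^1_tL^2}\lesssim\br N^{-14}Y .$$
Duhamel's formula, Minkowski's inequality and Lemma \ref{lem-wave} give $\|w\|_{L^\infty_tH^{14}}\lesssim Y$ and, for $1\le q\le\infty$,
\begin{equation}\label{west}
\begin{aligned}
&\|w_N\|_{L^q_tL^2}\lesssim(\nu N^2)^{-\frac1q}Y_N,&&\|w_N\|_{L^4_tL^\infty}\lesssim NY_N,\\
&\|w_N^{\rm g}\|_{L^1_tL^\infty}\lesssim\nu^{-\frac12}\ell_NY_N,&&\|w_N^{\rm g}\|_{L^\infty_zL^2_{t,y}}\lesssim N^{\frac12}Y_N .
\end{aligned}
\end{equation}
Each spatial derivative costs a factor $N$ in these estimates.

By \eqref{defV} and \eqref{hyp2}, $V_M$ is on $I$ a superposition of waves $e^{-(t-\tau)\cL}\bP f$ with $\tau\le T_*$. The total $L^1$ norm of their data is $O(\ve\br M^{-20})$. We apply \eqref{A3} and \eqref{A4} and sum over $M$. Together with the linear energy estimate, this gives
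\begin{gather}
\|V\|_{L^\infty_tH^{120}}+\nu^{\frac12}\|\na V\|_{L^2_tH^{120}}\lesssim\ve,\qquad \|V\|_{L^2_tW^{15,\infty}}+\|(V^3,\pa_yV)\|_{L^1_tW^{14,\infty}}\lesssim\ve L,\label{V1}\\
\|Z\,\na^iV\|_{L^1_tL^2}\lesssim\ve L^2\|Z\|_{L^\infty_zL^2_{t,y}}\qquad\text{for every function }Z\text{ and }0\le i\le15.\label{V2}
\end{gather}

\subsection{High frequencies}

\begin{lemm}\label{lem-high}
Under \eqref{bootY} we have $\|\na^{121}w\|_{L^2_tL^2}\lesssim\ve\nu^{-20-\frac12}$.
\end{lemm}

\begin{proof}
Let $\|\cdot\|_K$ be the $L^2$ norm with weight $K$. In this norm the Coriolis, pressure and transport terms of the equation for $v$ do no work. Hence $\nu\|\na v\|_{L^2_tL^2}^2\lesssim\ve^2$. The standard commutator estimate gives
$$\frac d{dt}\|\na^{120}v\|_K^2+2\nu\|\na^{121}v\|_K^2\lesssim\|\na v\|_{L^\infty}\|\na^{120}v\|_K^2+\|F\|_{H^{120}}\|\na^{120}v\|_K .$$
By \eqref{bootY},
$$\|\na v\|_{L^\infty}\lesssim\nu^{\frac23}+\nu^{-\frac23}\|\na V\|_{L^\infty}^2 .$$
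By \eqref{V1}, the last term has integral $O(1)$ over $I$. For the first term we split the frequencies at a large multiple of $\nu^{-1/6}$ and find
$$C\nu^{\frac23}\|\na^{120}v\|_K^2\le\nu\|\na^{121}v\|_K^2+C'\nu^{-40}\,\nu\|\na v\|_K^2 .$$
Gronwall's inequality yields $\nu\|\na^{121}v\|_{L^2_tL^2}^2\lesssim\nu^{-40}\ve^2$. We subtract $V$ using \eqref{V1}.
\end{proof}

\subsection{Proof of Proposition \ref{p2}}

We estimate the right-hand side of \eqref{eqw} in $L^1_tH^{14}$. The term $F$ is $O(\ve^2)$ by assumption.

\medskip
\noindent\textbf{Step 1: the source.} Since $V\cdot\na V=V^2\pa_yV+V^3\pa_zV$, \eqref{V1} gives
$$\|V\cdot\na V\|_{L^1_tH^{14}}\lesssim\ve^2L .$$

\noindent\textbf{Step 2: the terms linear in $w$.} Take a dyadic $N_1\approx\nu^{-1/5}$. Let $w_{lo}=\sum_{N\le N_1}w_N$ and $w_{hi}=w-w_{lo}$. By \eqref{V1} and Lemma \ref{lem-high},
$$\|V\cdot\na w_{hi}+w_{hi}\cdot\na V\|_{L^1_tH^{14}}\lesssim\ve L\|w_{hi}\|_{L^2_tH^{15}}\lesssim\ve L\,N_1^{-106}\,\ve\nu^{-20-\frac12}\lesssim\ve^2L\nu^{\frac7{10}} .$$
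For the low frequencies, the two terms with a good component of $V$ satisfy
$$\|V^3\pa_zw_{lo}+w_{lo}^2\pa_yV\|_{L^1_tH^{14}}\lesssim\ve L\|w_{lo}\|_{L^\infty_tH^{15}}\lesssim\ve LN_1Y .$$
The other two terms contain a good component of $w$. By the Leibniz rule, \eqref{V2} and the last estimate in \eqref{west},
$$\|V^2\pa_yw_{lo}+w_{lo}^3\pa_zV\|_{L^1_tH^{14}}\lesssim\ve L^2\sum_{N\le N_1}\br N^{15}N^{\frac12}Y_N\lesssim\ve L^2N_1^{\frac32}Y .$$

\noindent\textbf{Step 3: the term quadratic in $w$.} Let $N_+=\max\{M,N\}$ and $N_-=\min\{M,N\}$. We bound $w_M\cdot\na w_N$ in two ways using \eqref{west}. First, we place the factor of lower frequency in $L^4_tL^\infty$ and the other in $L^{4/3}_tL^2$. This gives
$$\|w_M\cdot\na w_N\|_{L^1_tL^2}\lesssim\nu^{-\frac34}N_-N_+^{-\frac12}Y_MY_N .$$
Second, we place the good component in $L^1_tL^\infty$ and the other factor in $L^\infty_tL^2$. This gives
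$$\|w_M^2\pa_yw_N+w_M^3\pa_zw_N\|_{L^1_tL^2}\lesssim\nu^{-\frac12}\ell_{N_-}N_+Y_MY_N .$$
The product has frequency $O(N_+)$. For $a_1,a_2>0$ we have $\sum_N\min\{a_1N^{-1/2},a_2N\}\lesssim a_1^{2/3}a_2^{1/3}$. Summing first in $N_+$, we obtain
$$\|w\cdot\na w\|_{L^1_tH^{14}}\lesssim\nu^{-\frac23}Y^2\sum_{N_-}N_-^{\frac23}\,\ell_{N_-}^{\frac13}\br{N_-}^{-14}\lesssim\nu^{-\frac23}LY^2 .$$

The three steps give
$$Y\lesssim\ve^2L+\big(\ve L^2\nu^{-\frac3{10}}+\nu^{-\frac23}LY\big)Y .$$
The bracket is $O(L^{-1})$ by \eqref{bootY}. Hence $Y\lesssim\ve^2L$. The bound on $u_0=V+w$ follows from \eqref{V1}.\qed

\section{Energy estimates for the non-zero modes at late times}\label{s6}

We prove Proposition \ref{p3}. In the original variables, $f=u_{\ne}$ and $v=u_0$ satisfy
\begin{gather*}
\pa_tf+y\pa_xf+Jf-\nu\Delta f+v\cdot\na f+f\cdot\na v+(f\cdot\na f)_{\ne}+\na p_{\ne}=0,\\
-\Delta p_{\ne}=\dive\big(\tilde Jf+2f\cdot\na v+(f\cdot\na f)_{\ne}\big).
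\end{gather*}
We pair the first equation with $\mu^2Kf$ in $L^2$.

On the Fourier side $y\pa_x$ becomes $-k\pa_{\zeta_2}$. Since $k\pa_{\zeta_2}\log\mu=\chi_*g$, this term produces the damping $\chi_*g$. Because $\mu f$ is divergence free, the pressure contributes only $(\kappa-1)\br{\mu\pa_xp_{\ne},\mu f^1}$. Its linear part is bounded by Lemma \ref{lem-lin}. Its remaining part is controlled by the $L^2$ boundedness of $\pa_x\Delta^{-1}\dive$. Finally, $\br{v\cdot\na\mu f,K\mu f}=0$.

With $\mathcal I=\|\Theta^{1/2}\mu\hat f\|_{L^2}^2$, \eqref{mu1} therefore gives
$$\frac d{dt}\|\mu f\|_K^2+c\,\mathcal I\lesssim|\br{[\mu,v\cdot\na]f,K\mu f}|+\big(\|\mu(f\cdot\na v)\|_{L^2}+\|\mu(f\cdot\na f)_{\ne}\|_{L^2}\big)\|\mu f\|_{L^2}.$$
Note that $\mathcal I\ge\nu^{1/3}\|\mu f\|_{L^2}^2+\nu\|\na\mu f\|_{L^2}^2$, and that $\|\br d^{12}\hat v(d)\|_{L^1(\R^2)}\lesssim\|v\|_{H^{14}}$. By \eqref{mu2} and Young's inequality, the two terms containing $v$ are bounded by
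$$CL\nu^{-\frac13}\|v\|_{H^{14}}\,\mathcal I\lesssim L^{-2}\mathcal I .$$
The last term is at most
$$C\nu^{-\frac43}\|f\|_{L^\infty}\|\na f\|_{L^2}\|\mu f\|_{L^2}\lesssim\nu^{-\frac43+3-\frac23}\,\mathcal I=\nu\,\mathcal I .$$
For small $\nu$ all these terms are absorbed. Hence
$$\frac d{dt}\|\mu f\|_K^2+2c_2\nu^{\frac13}\|\mu f\|_K^2\le0 .$$
The proposition follows because $1\le\mu\lesssim\nu^{-4/3}$.\qed

\section{Proof of the main theorems}\label{s7}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
We take $\epsilon_0\le1$, so that $\ve\le\nu^{1/3}L^{-3}$.

\medskip
\noindent\textbf{Step 1: $t\le T_*$.} Choose $R=1$ and $T=T_*$. Then $\|u_{in}\|_{\sigma+1}\lesssim\ve$ and $\rho\lesssim L/\theta$. So \eqref{cond} holds as soon as $\ve\le c\,\theta^3\nu^{1/3}L^{-3}$ with $c$ small, and this is \eqref{small}. Proposition \ref{p1} gives
\begin{equation}\label{early}
\|u_0(t)\|_{H^{125}}+e^{c_0\nu t^3}\|U_{\ne}(t)\|_{H^{125}}\lesssim\ve\qquad(0\le t\le T_*).
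\end{equation}
In particular $\|\psi\|_{W^{122,\infty}}\lesssim\ve T_*\le1$. Hence
$$\|\na u\|_{L^\infty}\lesssim\ve+\ve\br te^{-c_0\nu t^3}\lesssim\ve\nu^{-\frac13}.$$
The first identity in \eqref{bne} reads
$$tU^2_{\ne}=U^1_{\ne}-U_{\ne}\cdot\na\psi+\pa_X^{-1}(\pa_yU^2_{\ne}+\pa_zU^3_{\ne}),$$
so $t\|u^2_{\ne}\|_{L^2}\lesssim\|U_{\ne}\|_{H^1}$. This proves \eqref{main1} and \eqref{main2} on $[0,T_*]$.

Since $(u\cdot\na u)_0=\dive(U\otimes U)_0$, \eqref{early} also gives
\begin{equation}\label{force}
\|(u\cdot\na u)_0\|_\cX\lesssim\ve^2\qquad(0\le t\le T_*).
\end{equation}
As $\ve T_*\le1$, the first condition in \eqref{hyp2} holds. At the final time,
\begin{equation}\label{atT}
\|u_{\ne}(T_*)\|_{L^2}\lesssim\ve e^{-c_0L^3},\qquad \|u_{\ne}(T_*)\|_{H^{122}}\lesssim\ve T_*^{122}e^{-c_0L^3}.
\end{equation}

\noindent\textbf{Step 2: $t\ge T_*$.} Let $c_3=c_2/122$. Suppose that the solution exists on $I=[T_*,T_1]$ and that
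\begin{equation}\label{bootf}
\|u_{\ne}(t)\|_{H^{121}}\le\ve\nu^3e^{-c_3\nu^{1/3}(t-T_*)}\qquad(t\in I).
\end{equation}
By \eqref{atT}, this holds for $T_1$ close to $T_*$. It implies the second condition in \eqref{hyp2}. So Proposition \ref{p2} gives $\|u_0\|_{H^{14}}\lesssim\ve$ on $I$. Proposition \ref{p3} now applies and gives
\begin{equation}\label{late}
\|u_{\ne}(t)\|_{L^2}\lesssim\ve\nu^{-\frac43}e^{-c_0L^3}e^{-c_2\nu^{1/3}(t-T_*)} .
\end{equation}

On $I$ we have $\|u\|_{L^2}+\|\na u\|_{L^\infty}\lesssim\ve$. The commutator of $\na^{122}$ with $y\pa_x$ has order $122$. So the unweighted energy estimate for \eqref{eq}, followed by interpolation, yields
$$\frac d{dt}\|\na^{122}u\|_{L^2}^2+\|\na^{122}u\|_{L^2}^2\le C\|\na^{122}u\|_{L^2}^2-2\nu\|\na^{123}u\|_{L^2}^2\lesssim\nu^{-122}\ve^2 .$$
With \eqref{early} and \eqref{atT}, this gives $\|u\|_{H^{122}}\lesssim\nu^{-61}\ve$ on $I$. Interpolating with \eqref{late}, we obtain
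$$\|u_{\ne}(t)\|_{H^{121}}\lesssim\ve\nu^{-61}e^{-c_0L^3/122}e^{-c_3\nu^{1/3}(t-T_*)} .$$
For small $\nu$ this strictly improves \eqref{bootf}. Hence the solution is global, and all these bounds hold for every $t\ge T_*$. This proves \eqref{main1}.

Since $\nu^{1/3}T_*=L$, the right-hand side of \eqref{late} is at most $C\ve\nu e^{-c_2\nu^{1/3}t}$. This proves \eqref{main2} for $t\ge T_*$.

\medskip
\noindent\textbf{Step 3: dispersion and convergence.} By \eqref{defV}, \eqref{force} and \eqref{A3},
$$\|V(t)\|_{L^\infty}\lesssim\ve\br t^{-\frac12}+\ve^2T_*^{\frac12},\qquad \|(V^3,\pa_yV)(t)\|_{L^\infty}\lesssim\ve\br t^{-1}+\ve^2\log T_* .$$
Since $\|w\|_{H^{14}}\lesssim\ve^2L$, we get \eqref{main3}. Finally, $(\pa_t+\cL)u_0\in L^1(\R_+;H^{14})$, and $e^{-t\cL}$ is bounded and tends strongly to zero in $H^{14}$. So $u_0(t)\to0$ in $H^{14}$ by dominated convergence. The non-zero modes tend to zero by \eqref{bootf}.
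\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Take $s=1$, so that $\theta=1$. Since $R\ge L^2$, we have $\rho\lesssim1$. Let $T=\delta\nu^{-1/3}$, $a=R^{1/2}\nu^{1/3}$ and $G(y,z)=e^{-(y^2+z^2)/2}$. We choose
$$u_{in}=a\Big(-R^{-1}\sin x\,(\pa_zG)\big(\tfrac yR,\tfrac zR\big),\ 0,\ \cos x\,G\big(\tfrac yR,\tfrac zR\big)\Big).$$
This field is divergence free and has no zero modes. It satisfies $\|u_{in}\|_{\cG^1}\lesssim aR=R^{3/2}\nu^{1/3}$ and $\|u_{in}\|_{\sigma+1}\lesssim a$. The left-hand side of \eqref{cond} is $O(\delta)$. For small $\delta$, Proposition \ref{p1} therefore gives $\|U\|_\sigma\lesssim a$ and $T\fa\lesssim\delta$ on $[0,T]$. The constants do not depend on $\delta$.

The third component of \eqref{eqU} contains no Coriolis term:
$$\pa_tU^3_{\ne}=-(b\cdot\na U^3)_{\ne}-(\pa_z-\pa_z\psi\,\pa_X)\sD^{-1}(Q^L+Q^N)+\nu\Delta_\psi U^3_{\ne}.$$
By Lemmas \ref{lem-tr}--\ref{lem-p} and \eqref{fact},
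$$\|b\cdot\na U\|_3+\|\na_\psi\sD^{-1}Q^N\|_3+\|S\sD^{-1}Q^L\|_3\lesssim\fa\,a,\qquad \|\Delta_\psi U_{\ne}\|_3\lesssim\br t^2a .$$
By \eqref{orr}, $\|\pa_z\sD^{-1}Q^L\|_2\lesssim R^{-1}\br t^{-1}\|Q^L\|_4\lesssim a/(R\br t)$. We integrate in time, fix $\delta$ small, and then take $\nu$ small. This gives
$$\|U^3_{\ne}(T)-u^3_{in}\|_{L^\infty}\le Ca\big(\delta+L/R+\delta^3\big)\le a/4 .$$
Thus $U^3(T,0,0,0)-U^3(T,\pi,0,0)\ge\frac32a$, and so $\|\pa_XU^3(T)\|_{L^\infty}\ge a/3$.

Finally, $\|\na\psi\|_{L^\infty}\lesssim t\fa\lesssim1$. Hence at time $T$
$$\pa_yu^3-\pa_zu^2=-T\pa_XU^3+O(a)\qquad\text{in }L^\infty .$$
Therefore $\|\curl u(T)\|_{L^\infty}\ge aT/4=\delta R^{1/2}/4$.
\end{proof}

The first case of \eqref{dich} follows from \eqref{main1}. For the second, take $R=\nu^{-\alpha'}$ with $\alpha'=\min\{\frac1{15},\frac12(\frac13-\alpha)\}$ in Theorem \ref{th3}.

\appendix
\section{Dispersive, Strichartz and bilinear estimates}\label{app}

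Write $(\eta,l)=\varrho(\cos\vartheta,\sin\vartheta)$. A divergence-free Fourier mode on $\R^2$ has the form $a_1e_1+a_2(0,\sin\vartheta,-\cos\vartheta)$. In the coordinates $(a_1,a_2)$, the operator $\bP J$ acts by
$$\sin\vartheta\begin{pmatrix}0&1-\beta\\ \beta&0\end{pmatrix}.$$
The constant matrix has eigenvalues $\pm i\sqrt{B_\beta}$. Hence $e^{-t\cL}\bP$ has the symbol
\begin{equation}\label{symb}
\sum_\pm e^{\pm i\sqrt{B_\beta}\,t\sin\vartheta-\nu\varrho^2t}\,a_\pm(\vartheta),
\end{equation}
where the matrices $a_\pm$ are smooth and their third rows are divisible by $\cos\vartheta$.

In the next lemma, the uniform rates $\br t^{-1/2}$ and $\br t^{-1}$ are known; see \cite{EW} and \cite[Appendix A]{LSWWZ}. We follow the polar coordinate argument of \cite{LSWWZ} and add the decay in $z$.

\begin{lemm}\label{lem-ker}
Let $a$ be smooth and periodic, let $\varphi\in C_c^\infty(0,\infty)$, and put
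$$\cK(t,y,z)=\int_{\R^2}e^{i(y\eta+zl+t\sin\vartheta)}a(\vartheta)\varphi(\varrho)\,d\eta\,dl .$$
Then $|\cK|\lesssim\br z^{-1/2}(\br t+|z|)^{-1/2}$. If $a/\cos\vartheta$ is smooth, then also $|\cK|\lesssim\br t^{-1}$.
\end{lemm}

\begin{proof}
Let $d=|(y,z)|$. We have $\cK=\int_0^{2\pi}e^{it\sin\vartheta}q(\vartheta)\,d\vartheta$, where
$$q(\vartheta)=a(\vartheta)\Phi(y\cos\vartheta+z\sin\vartheta),\qquad \Phi(\tau)=\int_0^\infty e^{i\tau\varrho}\varphi(\varrho)\varrho\,d\varrho .$$
The function $\Phi$ is a Schwartz function, and its argument is monotone on each of two half circles. Hence $\|q\|_{L^\infty}+\|q'\|_{L^1}\lesssim1$ and $\|q\|_{L^1}\lesssim\br d^{-1}$. If $a/\cos\vartheta$ is smooth, one integration by parts gives $|\cK|\lesssim\br t^{-1}$.

We use van der Corput's lemma \cite[Chapter VIII]{St} in the following form. For any arc $\mathcal C$,
$$\Big|\int_{\mathcal C}e^{it\sin\vartheta}q\,d\vartheta\Big|\lesssim\min\Big\{|t|^{-\frac12},\ \big(|t|\min_{\mathcal C}|\cos\vartheta|\big)^{-1}\Big\}\big(\|q\|_{L^\infty(\mathcal C)}+\|q'\|_{L^1(\mathcal C)}\big).$$
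So far we have $|\cK|\lesssim\min\{\br t^{-1/2},\br z^{-1}\}$. It remains to prove $|\cK|\lesssim|tz|^{-1/2}$ for $|t|,|z|\ge1$.

On the two arcs where $|\cos\vartheta|\ge|z|/(4d)$, the integral is bounded both by $Cd/|tz|$ and by $C/d$. It is therefore $O(|tz|^{-1/2})$.

On the other two arcs $|\sin\vartheta|\ge\frac34$, so $|y\cos\vartheta+z\sin\vartheta|\ge|z|/2$. There $\|q\|_{L^\infty}+\|q'\|_{L^1}\lesssim|z|^{-1}$, and the integral is $O(|t|^{-1/2}|z|^{-1})$.
\end{proof}

\begin{lemm}\label{lem-wave}
Let $\hat f$ be supported in $\{N/2\le\varrho\le2N\}$. For $t\ge0$ put $W(t)=e^{-t\cL}\bP f$ and $W^{\rm g}=(W^3,N^{-1}\pa_yW)$. With $\ell_N=\log(2+(\nu N^2)^{-1})$ and $1\le q\le\infty$, we have
\begin{gather}
\|W\|_{L^q_tL^2}\lesssim(\nu N^2)^{-\frac1q}\|f\|_{L^2},\qquad \|W\|_{L^4_tL^\infty}\lesssim N\|f\|_{L^2},\label{A1}\\
\|W^{\rm g}\|_{L^1_tL^\infty}\lesssim\nu^{-\frac12}\ell_N\|f\|_{L^2},\qquad \|W^{\rm g}\|_{L^\infty_zL^2_{t,y}}\lesssim N^{\frac12}\|f\|_{L^2},\label{A2}\\
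\br t^{\frac12}\|W(t)\|_{L^\infty}+\br t\|W^{\rm g}(t)\|_{L^\infty}\lesssim N^2e^{-c\nu N^2t}\|f\|_{L^1},\label{A3}\\
\|WZ\|_{L^1_tL^2}\lesssim N^{\frac32}\ell_N^2\|f\|_{L^1}\|Z\|_{L^\infty_zL^2_{t,y}}\qquad\text{for every function }Z.\label{A4}
\end{gather}
\end{lemm}

\begin{proof}
The first bound in \eqref{A1} follows from \eqref{symb} and Plancherel's theorem.

On the annulus, $e^{\nu t\Delta}$ is convolution with a kernel bounded by $Ce^{-c\nu N^2t}N^2\br{N(y,z)}^{-3}$. All the norms in the lemma are monotone and invariant under spatial translations. By \eqref{symb} and Minkowski's inequality, we may therefore replace the components of $W$ by
$$e^{-c\nu N^2t}\,\cK_N(t)*f,\qquad \cK_N(t,y,z)=N^2\cK\big(\pm\sqrt{B_\beta}\,t,Ny,Nz\big),$$
with $\cK$ as in Lemma \ref{lem-ker}. For the components of $W^{\rm g}$, the amplitude $a$ is divisible by $\cos\vartheta$. Then \eqref{A3} is immediate.

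\emph{Strichartz estimates.} The operator $TT^*$ associated with $f\mapsto\cK_N(t)*f$ has a kernel of the same type. It is bounded by $CN^2\br{t-t'}^{-1/2}$, so the Hardy--Littlewood--Sobolev inequality gives the second bound in \eqref{A1}. For the good components the kernel is bounded by $CN^2\br{t-t'}^{-1}$. On any time interval $I'$ of length $(\nu N^2)^{-1}$, Young's inequality then gives
$$\|\cK_N*f\|_{L^1(I';L^\infty)}\le|I'|^{\frac12}\|\cK_N*f\|_{L^2(I';L^\infty)}\lesssim|I'|^{\frac12}N\ell_N^{\frac12}\|f\|_{L^2}=\nu^{-\frac12}\ell_N^{\frac12}\|f\|_{L^2}.$$
Summing over consecutive intervals with the factor $e^{-c\nu N^2t}$ proves the first bound in \eqref{A2}.

\emph{Local smoothing.} Fix $z$. For $\eta\ne0$, the map $l\mapsto\sin\vartheta$ is increasing, with derivative $\cos^2\vartheta/\varrho$. We change variables accordingly and apply Plancherel's theorem in $(t,y)$. For the good components this gives
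$$\|(\cK_N*f)(\cdot,\cdot,z)\|_{L^2_{t,y}}^2\lesssim\int\frac{\varrho\,|a(\vartheta)|^2}{\cos^2\vartheta}\,|\hat f|^2\,d\eta\,dl\lesssim N\|f\|_{L^2}^2 ,$$
which is the second bound in \eqref{A2}.

\emph{The bilinear estimate.} By Minkowski's inequality and translation invariance, it suffices to estimate $e^{-c\nu N^2t}\cK_NZ$. Let $I_i=\{t:2^i\le1+t<2^{i+1}\}$ for $i\ge0$. Lemma \ref{lem-ker} gives
$$\Big\|\sup_{t\in I_i,\ y\in\R}|\cK_N|\Big\|_{L^2_z}\lesssim N^{\frac32}\big\|\br z^{-\frac12}(2^i+|z|)^{-\frac12}\big\|_{L^2_z}\lesssim N^{\frac32}2^{-\frac i2}(1+i)^{\frac12}.$$
Therefore
$$\|\cK_NZ\|_{L^1(I_i;L^2)}\le2^{\frac i2}\|\cK_NZ\|_{L^2(I_i\times\R^2)}\lesssim N^{\frac32}(1+i)^{\frac12}\|Z\|_{L^\infty_zL^2_{t,y}} .$$
Since $\sum_{i\ge0}(1+i)^{1/2}e^{-c\nu N^2(2^i-1)}\lesssim\ell_N^2$, we obtain \eqref{A4}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BGM1} J. Bedrossian, P. Germain and N. Masmoudi, On the stability threshold for the 3D Couette flow in Sobolev regularity, \emph{Ann. of Math.} 185 (2017).
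\bibitem{BGM2} J. Bedrossian, P. Germain and N. Masmoudi, Dynamics near the subcritical transition of the 3D Couette flow I: Below threshold case, \emph{Mem. Amer. Math. Soc.} 266 (2020).
\bibitem{BM} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, \emph{Publ. Math. IH\'ES} 122 (2015).
\bibitem{BMV} J. Bedrossian, N. Masmoudi and V. Vicol, Enhanced dissipation and inviscid damping in the inviscid limit of the Navier--Stokes equations near the two dimensional Couette flow, \emph{Arch. Ration. Mech. Anal.} 219 (2016).
\bibitem{CZ} P. Chen and Z. Zhang, The stability threshold for Boussinesq equations around stratified Couette flow with unequal viscosity and thermal diffusivity on $\T\times\R^2$, arXiv:2609.29916.
\bibitem{CWZ} Q. Chen, D. Wei and Z. Zhang, Transition threshold for the 3D Couette flow in a finite channel, \emph{Mem. Amer. Math. Soc.} 296 (2024).
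\bibitem{CDW1} M. Coti Zelati, A. Del Zotto and K. Widmayer, Stability of viscous three-dimensional stratified Couette flow via dispersion and mixing, arXiv:2402.15312.
\bibitem{CDW2} M. Coti Zelati, A. Del Zotto and K. Widmayer, On the stability of viscous three-dimensional rotating Couette flow, arXiv:2501.17735.
\bibitem{EW} T. M. Elgindi and K. Widmayer, Sharp decay estimates for an anisotropic linear semigroup and applications to the surface quasi-geostrophic and inviscid Boussinesq systems, \emph{SIAM J. Math. Anal.} 47 (2015).
\bibitem{HLSWX} W. Huang, Z. Luo, Y. Sun, J. Wu and X. Xu, Stability for 3D rotating Boussinesq equations near the Couette flow and stratified temperature, arXiv:2611.00964.
\bibitem{HSX} W. Huang, Y. Sun and X. Xu, On the Sobolev stability threshold for 3D Navier--Stokes equations with rotation near the Couette flow, arXiv:2409.05104.
\bibitem{JW} C. Jurja and K. Widmayer, Long-time stability of a stably stratified rest state in the inviscid 2D Boussinesq equation, arXiv:2408.15154.
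\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle, \emph{Comm. Pure Appl. Math.} 46 (1993).
\bibitem{LO} C. D. Levermore and M. Oliver, Analyticity of solutions for a generalized Euler equation, \emph{J. Differential Equations} 133 (1997).
\bibitem{LSWWZ} M. Li, C. Sun, C. Wang, D. Wei and Z. Zhang, Transition threshold for the Navier--Stokes--Coriolis system at high Reynolds numbers, arXiv:2511.21294.
\bibitem{MZ} N. Masmoudi and W. Zhao, Stability threshold of two-dimensional Couette flow in Sobolev spaces, \emph{Ann. Inst. H. Poincar\'e C} 39 (2022).
\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{TTRD} L. N. Trefethen, A. E. Trefethen, S. C. Reddy and T. A. Driscoll, Hydrodynamic stability without eigenvalues, \emph{Science} 261 (1993).
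\bibitem{WZ1} D. Wei and Z. Zhang, Transition threshold for the 3D Couette flow in Sobolev space, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{WZ2} D. Wei and Z. Zhang, Nonlinear enhanced dissipation and inviscid damping for the 2D Couette flow, \emph{Tunis. J. Math.} 5 (2023).
\end{thebibliography}

\end{document}
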